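\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quadratic Waring's problem with congruence conditions]{Nearly quadratic bounds for the quadratic Waring's problem with congruence conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 11E12, 11E25}
\keywords{Waring's problem, Sums of squares, Representations of cosets}

\begin{abstract}
Let $g_\Delta(n)$ be the number of odd squares needed to represent every complete quadratic polynomial in $n$ variables that is a sum of odd squares. We prove that
$n^2/\log^2 n\ll g_\Delta(n)\ll n^2\sqrt{\log n\log\log n}$.
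The previous upper bound was an exponential of $\sqrt n$. We also treat an arbitrary modulus $q$: the corresponding invariant is $(q+n)^{2+o(1)}$ uniformly in $q$ and $n$, and it is asymptotic to $q^2$ when $n=o(q/\log^2q)$. One ingredient is that an integral symmetric $n\times n$ matrix with least eigenvalue at least $Cn\log\log n$ is a sum of squares. We show that this order of magnitude is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Lagrange's Four-Square Theorem is the first case of a question raised by Mordell \cite{M}. If a quadratic form in $n$ variables is a sum of squares of integral linear forms, how many squares may be needed? Write $g_\Z(n)$ for the answer. Mordell and Ko \cite{Ko} found that $g_\Z(n)=n+3$ for $n\le5$. For large $n$, Kim and Oh \cite{KO} gave an exponential bound, which Beli, Chan, Icaza and Liu \cite{BCIL} lowered to $O(e^{(4+2\sqrt2+\varepsilon)\sqrt n})$. Subexponential bounds over number fields followed in \cite{CI,KY}.

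D. Kim \cite{K} added a congruence condition. A quadratic polynomial is \emph{complete} if it equals $Q(\mathbf x+\mathbf w)$ for a positive definite form $Q$ and a rational vector $\mathbf w$. For $q\ge2$ and $a\in\Z$, consider the polynomials
\begin{equation}\label{rep}
f=(qp_1+a)^2+\cdots+(qp_r+a)^2,\qquad p_i\in\Z[x_1,\dots,x_n],\quad \deg p_i\le1.
\end{equation}
Let $g_q(n)$ be the least $g$ such that every complete polynomial of the shape \eqref{rep} with $a=1$ has such an expression with $r\le g$. Kim's invariant is $g_\Delta(n)=g_2(n)$, and his main theorem is $g_\Delta(n)=O(e^{(4+2\sqrt2+\varepsilon)\sqrt n})$.

We show that the growth is polynomial and find its exponent. The letters $c$ and $C$ denote positive absolute constants.

\begin{thm}\label{thm1}
For $n\ge3$ we have
\[c\,\frac{n^2}{\log^2n}\le g_\Delta(n)\le Cn^2\sqrt{\log n\,\log\log n}.\]
The same bounds hold for $g_\Z(n)$.
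\end{thm}

The upper bound extends to every modulus and residue, and it does not need completeness.

\begin{thm}\label{thm2}
Let $n\ge3$, $q\ge2$ and $a\in\Z$. Every polynomial of the shape \eqref{rep} has such an expression with
\[r\le q^2+Cqn\log^2(qn)+Cn^2\sqrt{\log n\,\log\log n}.\]
Moreover, $g_q(n)\ge\max\{q^2-2q,\ cn^2/\log^2n\}$. Hence $g_q(n)=(q+n)^{2+o(1)}$ as $q+n\to\infty$, and $g_q(n)\sim q^2$ if $n=o(q/\log^2q)$.
\end{thm}

The proof uses a criterion for being a sum of squares. Its simplest case is sharp.

\begin{thm}\label{thm3}
Let $n$ be large. Every integral symmetric $n\times n$ matrix with least eigenvalue at least $Cn\log\log n$ equals $TT^t$ for some integral matrix $T$. This is false with $cn\log\log n$ in place of $Cn\log\log n$.
\end{thm}

We do not determine the exact order of $g_\Delta(n)$: the two bounds in Theorem \ref{thm1} differ by a factor $(\log n)^{5/2+o(1)}$.

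As in \cite{BCIL,K}, we round a real square root of a matrix and absorb the error. In place of balanced HKZ reduction, we select a basis from a given long representation by the barrier method of Batson, Spielman and Srivastava \cite{BSS}. Errors are absorbed by tables of short vectors. This device adapts Lupanov's decomposition of matrices \cite{Lu} and the random subset sums of Erd\H os and R\'enyi \cite{ER}.

Section \ref{prelim} fixes notation, and Section \ref{geom} reduces the upper bounds to a statement about lattice points. Section \ref{lemmas} contains three lemmas. The criterion is proved in Section \ref{criterion}, the upper bounds in Section \ref{upper}, and all lower bounds in Section \ref{lower}.

\section{Lattices and symmetric tensors}\label{prelim}

From now on $n$ exceeds a suitable absolute constant, $L=\log\log n$, and $d\le n$. The constants $c,C$ may change from line to line.

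Let $\Lambda$ be a full lattice in a real vector space $V$ of dimension $d$. We identify symmetric tensors with symmetric matrices, ordered by positive semidefiniteness, and write
\[x^2=xx^t,\qquad x\cdot y=xy^t+yx^t.\]
We often use $(x+y)^2\le(1+\varepsilon)x^2+(1+1/\varepsilon)y^2$. A \emph{square} is a tensor $x^2$ with $x\in\Lambda$. The squares generate the group $S(\Lambda)$ of symmetric tensors that are integral in a basis of $\Lambda$. Determinants are computed in such a basis. The symbol $\|\cdot\|$ denotes the operator norm.

A positive definite tensor $A$ defines the norm $|x|_A^2=x^tA^{-1}x$. We have $x^2\le|x|_A^2A$, and $\Lambda$ has covolume $(\det A)^{-1/2}$. By Minkowski's theorem, some nonzero $x\in\Lambda$ has $|x|_A^2\le d(\det A)^{-1/d}$.

All subspaces $W$ considered are spanned by lattice vectors. Let $A/W$ be the image of $A$ on $V/W$; it defines the quotient norm. Let $A_W$ be the tensor on $W$ that defines the restricted norm. It is a Schur complement, and it is the largest tensor on $W$ that is $\le A$. We have $\det A=\det A_W\det(A/W)$. If $X$ is a tensor on $W$ and $A-X$ is positive definite, then $(A-X)_W=A_W-X$.

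A random vector $\zeta$ in a Euclidean space is \emph{$\eta$-subgaussian} if $\E e^{\langle\phi,\zeta\rangle}\le e^{\eta|\phi|^2/2}$ for all $\phi$. In that case $\E\exp(\langle\phi,\zeta\rangle^2/4\eta)\le2$ for unit vectors $\phi$, so the next lemma applies to the matrices $\zeta^2$.

\begin{lem}\label{conc}
Let $M_1,\dots,M_s$ be random positive semidefinite $d\times d$ matrices. Suppose that $\E\exp(\phi^tM_i\phi/4\eta)\le2$, conditionally on the preceding matrices, for every $i$ and every unit vector $\phi$. Then $\sum M_i\le C\eta(s+d)I$ outside an event of probability at most $100^{-s-d}$.
\end{lem}
\begin{proof}
For fixed $\phi$, the probability that $\sum\phi^tM_i\phi>4\eta x$ is at most $2^se^{-x}$. Take a union bound over a $\frac14$-net of the sphere with at most $9^d$ points.
\end{proof}

An \emph{$\eta$-flag} is a sequence of independent vectors $b_1,\dots,b_d\in\Lambda$ whose Gram--Schmidt vectors satisfy $|b_i^*|^2\le\eta$. It need not generate $\Lambda$.

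\begin{lem}\label{round}
Let $b_1,\dots,b_d$ be an $\eta$-flag and let $x\in V$. One can achieve $x+\zeta\in\sum\Z b_i$ in either of the following ways:

\emph{(1)} with $\zeta$ random and $\eta$-subgaussian, and $|\zeta|^2\le d\eta$;

\emph{(2)} with $\zeta=\sum\theta_ib_i$, where $|\theta_i|\le1$ and $|\zeta|^2\le\sum|b_i|^2$.
\end{lem}
\begin{proof}
For (1), randomize Babai's nearest plane procedure. For $i=d,\dots,1$, move the coordinate along $b_i^*$ to one of the two adjacent admissible values, with mean displacement zero. Then $\zeta=\sum\theta_ib_i^*$, where the $\theta_i$ are martingale differences bounded by $1$. For (2), round the coordinates in the basis $(b_i)$ independently and without bias, and take the expectation of $|\zeta|^2$.
\end{proof}

\section{Geometric formulation of the problem}\label{geom}

Let $K$ be a large absolute constant, to be fixed in Section \ref{upper}. The constants $c,C$ in Sections \ref{lemmas}--\ref{upper} do not depend on $K$, and $n$ is large in terms of $K$. Put
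\[\ell=\log(qn),\qquad \mu=K\bigl(n\sqrt{L\log n}+q\ell^2\bigr).\]
Considering $q\le n$ and $q>n$ separately, one finds
\begin{equation}\label{mu}
\mu\le e^{2\ell},\qquad n\log\ell\le\mu/K,\qquad n^2L\ell\le2\mu^2/K^2.
\end{equation}

\begin{prop}\label{short}
Let $P_0$ be a family of $\lceil q^2+13\mu n\rceil$ points of $\Z^n$, with repetitions allowed. Then there is an identity in $S(\Z\oplus\Z^n)$,
\[\sum_{v\in P_0}(1,v)^2=\sum_{i=1}^r(t_i,u_i)^2,\]
with $r<|P_0|$ and $t_i\equiv\pm1\pmod q$ for all $i$.
\end{prop}

This gives the upper bounds in Theorems \ref{thm1} and \ref{thm2}. Indeed, identify the polynomials $p_i$ in \eqref{rep} with points of $\Z^{n+1}$, adding zero coordinates if $n$ is small. Apply the proposition in that dimension, and change signs so that $t_i\equiv1\pmod q$. The linear map $(t,u)\mapsto ta+qu$ then shortens every expression \eqref{rep} that is longer than the asserted bound. For $g_\Z(n)$, take $q=2$ and use the map $(t,u)\mapsto u$.

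\section{Lemmas}\label{lemmas}

The first lemma eliminates a quotient whose determinant is not too large.

\begin{lem}\label{pivot}
Let $A\in S(\Lambda)$ be positive definite, and let $b_1,\dots,b_d$ be an $\eta$-flag for $|\cdot|_A$. Let $W$ be the span of $b_1,\dots,b_k$, and put $s=d+\log\det(A/W)$. If $\eta s\le c$, then $A$ is the sum of at most $Cs$ squares and a tensor $A'\in S(\Lambda\cap W)$ with $A'\ge\frac12A_W$.
\end{lem}
\begin{proof}
Every integer $h\ge1$ can be written as $\sum_{l=1}^rt_l^2$ with positive integers $t_l$ such that $t_{l-1}\le2t_l$, $t_r=1$ and $r\le C\log 2h$. To see this, take $j$ maximal with $1+4+\cdots+4^j\le h$. Write the remainder, which is less than $4^{j+1}$, as a sum of at most four positive squares. List their roots in increasing order, followed by $2^j,\dots,2,1$.

Let $W_i$ be the span of $b_1,\dots,b_i$. Let $\phi_i:\Lambda\cap W_i\to\Z$ be onto with kernel $\Lambda\cap W_{i-1}$. The numbers $h_i=\phi_i^tA_{W_i}\phi_i$ are at least $1/\eta\ge1$, and $\prod_{i>k}h_i=\det(A/W)$.

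We treat $i=d,\dots,k+1$ in turn. Before step $i$ the remainder is $A_i=(A-X)_{W_i}\in S(\Lambda\cap W_i)$, where initially $X=0$. We abort if $X\le A/2$ ever fails. Write
\[A_i=hp^2+(A_i)_{W_{i-1}},\qquad h=\phi_i^tA_i\phi_i\le h_i,\qquad hp=A_i\phi_i\in\Lambda,\]
so that $\phi_i(p)=1$. Expand $h=\sum t_l^2$ as above, and put $t_0=0$, $\zeta_0=0$. For $l=1,\dots,r-1$, use Lemma \ref{round}(1) in $W_{i-1}$ to choose $\zeta_l\in W_{i-1}$ such that
\[u_l=t_lp+x_l\in\Lambda,\qquad x_l=\zeta_l-(t_{l-1}/t_l)\zeta_{l-1}.\]
Define $x_r,u_r$ by the same formulas with $\zeta_r=0$. Then $\sum t_lx_l=0$, so $u_r=hp-\sum_{l<r}t_lu_l$ lies in $\Lambda$, and $\sum u_l^2=hp^2+\sum x_l^2$. We subtract these squares and add $\sum x_l^2$ to $X$.

In all we use at most $Cs$ squares, and $X$ is at most $10$ times the sum of all the $\zeta^2$. By Lemma \ref{conc}, with positive probability $X\le C\eta sA\le A/2$ throughout. The process then ends as required.
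\end{proof}

The second lemma lets us bound the determinant.

\begin{lem}\label{tiny}
Let $1\le\lambda\le n^2$. Suppose that $A\in S(\Lambda)$ satisfies $A\ge3\lambda\sum b_i^2$ for independent $b_1,\dots,b_d\in\Lambda$. Then $A$ is the sum of at most $4d^2$ squares and a tensor $A''$ such that $\det A''\le n^{8d}$ and $A''\ge\lambda\sum b_i'^2$ for some independent $b_1',\dots,b_d'\in\Lambda$.
\end{lem}
\begin{proof}
Let $b$ run over the finitely many nonzero lattice vectors with $|b|_A^2\le n^{-6}$. Over real $t_b\ge0$ with $A'=A-\sum t_bb^2$ positive definite, maximize $\sum t_b+n^6\log\det A'$. Differentiating at a maximum shows that $|b|_{A'}^2\ge n^{-6}$, with equality if $t_b>0$. The inequality holds for all other nonzero lattice vectors too, since $A'\le A$. Hence $\det A'\le(dn^6)^d$.

By Carath\'eodory's theorem we may assume that at most $d^2$ of the $t_b$ are positive. Put $A''=A-\sum\lfloor t_b\rfloor b^2$. Then $A'\le A''\le2A'$, and $A-A''$ is a sum of at most $4d^2$ squares.

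Let $U$ be the span of the $b$ with $t_b>0$, so that $A'/U=A/U$. Take a basis of $U$ among these vectors. Complete it by some of the $b_i$, reduced modulo $\Lambda\cap U$ so that their components in $U$ have squared $A'$-norm at most $dn^{-6}$. The squares of their components orthogonal to $U$ sum to at most $A'/3\lambda$. The resulting vectors therefore satisfy $\sum b_i'^2\le(2/(3\lambda)+2d^2n^{-6})A'\le A'/\lambda$.
\end{proof}

Suppose that elements $\gamma_i$ of an abelian group are divided into \emph{batches}. The \emph{table} of a batch of $j$ elements is the list of the $3^j$ sums $\sum\epsilon_i\gamma_i$ with $\epsilon_i\in\{0,\pm1\}$. For a batch of vectors,
\begin{equation}\label{mass}
\sum_\epsilon\Bigl(\sum_i\epsilon_i\gamma_i\Bigr)^2\le3^j\sum_i\gamma_i^2.
\end{equation}
Below, the $\epsilon_i$ are independent and uniform in $\{0,\pm1\}$, and $\nu$ is an independent random vector of $\R^d$ with density $e^{-\pi|x|^2}$.

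\begin{lem}\label{table}
Let $H$ be a compact abelian group and $\iota:\R^d\to H$ a continuous homomorphism. Let $\gamma_i\in H$ be divided into $s$ batches, and suppose that the law of $\sum\epsilon_i\gamma_i+\iota(\nu)$ is at least half of the Haar probability measure. Let $(\gamma_\alpha)$ list the entries of two copies of all the tables. Then, for any $y_1,\dots,y_k\in H$ with $k\le d$, there are $z_\alpha\in\Z^k$ and $\nu_j\in\R^d$ such that
\[y_j=\sum_\alpha z_{\alpha j}\gamma_\alpha+\iota(\nu_j),\qquad \sum_\alpha z_\alpha^2\le C(s+d)I,\qquad\sum_j\nu_j^2\le CdI.\]
\end{lem}
\begin{proof}
We may assume $k=d$. First use one copy of the tables. For each $j$ and each table, pick a random entry $\alpha$ and set $z_{\alpha j}=\pm1$ with a random sign. Let all other $z_{\alpha j}$ vanish, and let the $\nu_j$ be independent copies of $\nu$. The resulting point of $H^d$ has law at least $2^{-d}$ times Haar measure.

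Fix a table and a unit vector $\phi$, and condition on the entries picked. For $\alpha$ in this table, $\langle\phi,z_\alpha\rangle$ is $\eta_\alpha$-subgaussian, where $\sum\eta_\alpha=1$. By convexity, $\E\exp(\frac14\sum_\alpha\langle\phi,z_\alpha\rangle^2)\le2$. Lemma \ref{conc} now shows that the two inequalities fail with probability at most $2\cdot100^{-d}$. So the compact set $Y\subset H^d$ of points attainable subject to them has measure greater than $\frac12$. Hence $Y+Y=H^d$.
\end{proof}

\section{A criterion for sums of squares}\label{criterion}

Put $D=dL$. The main step reduces an arbitrary large tensor to an integral matrix of norm $O(D)$.

\begin{lem}\label{reduce}
There is an absolute constant $C_0$ with the following property. Let $\Z^d\subset\Lambda\subset\R^d$, and let $B\in S(\Lambda)$ satisfy $B\ge C_0DI$ and $\det B\le n^{8d}$. Then $B$ is the sum of at most $Cdn^{3/5}$ squares and a matrix $F\in S(\Z^d)$ with $\|F\|\le CD$.
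\end{lem}
\begin{proof}
Let $G=\Lambda/\Z^d$, and let $\Delta=|G|^{-2}\det B$ be the determinant of $B$ in the standard basis. Let $\Gamma$ be the lattice with basis $g_i=\frac1{10}B^{1/2}\ee_i$. Put $H=(\R^d/\Gamma)\times G$ and $\iota(x)=(x,0)$. A pair $(p,u)\in\R^d\times\Lambda$ has a natural image in $H$. We think of $p$ as a real label for the lattice vector $u$.

\smallskip\noindent\emph{Step 1: random tables.}
Let $j_0$ be a large absolute integer. Let $j$ run over $j_0,2j_0,4j_0,\dots,J$, where $\frac14\log n<J\le\frac12\log n$. Put
\[\rho_j=9^{-j},\qquad\Sigma_j=\rho_jB/d,\qquad k_j=100jd,\qquad h=\lceil L\rceil.\]
Choose the following pairs independently, rounding as in Lemma \ref{round}(1).

(a) For $i\le d$ and $1\le l\le h$, take $p=3^{-l}g_i$ and round it to $u\in\Z^d$.

(b) Take $k_{j_0}$ pairs in which $p$ has density proportional to $\exp(-\pi|p|^2_{\Sigma_{j_0}})$, and $u$ is a rounding of $p$ into an independent uniformly random class of $G$.

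(c) For each $j$, take $k_j$ pairs in which $u\in\Lambda$ has probability proportional to $\exp(-\pi|u|_{\Sigma_j}^2)$, and $p=u+\sqrt{\rho_j}\,\nu$.

Each pair in (a) and (b) is a batch by itself. The pairs of level $j$ in (c) form batches of size $j$. There are at most $CD$ batches and at most $Cdn^{3/5}$ table entries.

By Poisson summation, a Gaussian sum over a coset of a lattice is largest for the zero coset. Completing the square shows that $\Sigma_j^{-1/2}u$ is $(1/2\pi)$-subgaussian in (c), as in \cite{Ba}. Since $B\ge dI$, the vector $B^{-1/2}p$ is $(\rho_j/d)$-subgaussian. Apply Lemma \ref{conc} and \eqref{mass} to (a), to (b) and to each level of (c). With probability at least $\frac9{10}$, the sums over all table entries satisfy
\begin{equation}\label{size}
\sum p^2\le\Bigl(\frac1{400}+C\sum_jj3^{-j}\Bigr)B\le\frac B{200},\qquad\sum(p-u)^2\le CDI.
\end{equation}

\smallskip\noindent\emph{Step 2: large Fourier coefficients.}
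For a pair of level $j$ in (c), let $f_j$ be the density of $(p,u\bmod\Z^d)$ on $\R^d\times G$, where $G$ has total measure $1$. Poisson summation gives $\sum_{u\in\Lambda}\exp(-\pi|u|^2_{\Sigma_j})\ge|G|(\rho_j/d)^{d/2}\Delta^{1/2}$. The sum of $\exp(-\pi|p-u|^2/\rho_j)$ over a class of $G$ is at most $2^d$. Hence
\[\|f_j\|_\infty\le2^d\rho_j^{-d}d^{d/2}\Delta^{-1/2}.\]
Beckner's inequality \cite{Be} states that $\|\hat f\|_r\le(r'^{1/r'}r^{-1/r})^{d/2}\|f\|_{r'}$ on $\R^d$, for $r\ge2$ and $1/r+1/r'=1$. It extends to $\R^d\times G$ by the Hausdorff--Young inequality on $G$ and Minkowski's inequality. With $r=2d$ it gives
\begin{equation}\label{beck}
\sum_{\chi\in\hat G}\int_{\R^d}|\hat f_j(\delta,\chi)|^{2d}\,d\delta\le\Bigl(\frac e{2d}\Bigr)^{d/2}\|f_j\|_\infty\le C^d\rho_j^{-d}\Delta^{-1/2}.
\end{equation}
Let $\Omega_j$ be the set of characters $(\delta,\chi)\in\hat H=\Gamma^*\times\hat G$ with $|\hat f_j|>\frac12$. The lattice $\Gamma^*$ has the fundamental domain $10B^{-1/2}[-\frac12,\frac12)^d$, of volume $10^d\Delta^{-1/2}$. Shifting $\delta$ by a point $\delta'$ of this domain changes $\hat f_j$ by at most $2\pi\E|\langle\delta',p\rangle|\le10\pi\sqrt{\rho_j}\le\frac14$. So \eqref{beck} yields
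\[|\Omega_j|\le C^d9^{jd}\le10^{jd}.\]

\smallskip\noindent\emph{Step 3: equidistribution.}
Let $\gamma_i\in H$ be the images of all the pairs chosen. The Fourier coefficient of $\sum\epsilon_i\gamma_i+\iota(\nu)$ at $\xi=(\delta,\chi)$ is
\[e^{-\pi|\delta|^2}\prod_i\frac{1+2\operatorname{Re}\xi(\gamma_i)}3.\]
We bound the expected sum of its absolute values over nontrivial $\xi$, using $|1+2x|\le2+x$ for $|x|\le1$. By Poisson summation, $\sum_\xi e^{-\pi|\delta|^2}\le|G|\Delta^{1/2}\le n^{4d}$.

Put $\kappa_i=\langle\delta,g_i\rangle\in\Z$. A pair from (b) has Fourier transform $\hat f_0(\xi)=\exp(-100\pi\rho_{j_0}|\kappa|^2/d)$ if $\chi$ is trivial, and $0$ otherwise. Every character lies outside $\Omega_J$, or in some $\Omega_{2j}\setminus\Omega_j$, or in $\Omega_{j_0}$. Thus the characters with $\hat f_0\le\frac12$ contribute at most
\[n^{4d}(5/6)^{k_J}+\sum_{j<J}10^{2jd}(5/6)^{k_j}+10^{j_0d}(5/6)^{k_{j_0}}\le\frac1{20}.\]
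If $\hat f_0>\frac12$, the pairs (b) contribute a factor at most $((2+\hat f_0)/3)^{k_{j_0}}\le\exp(-\rho_{j_0}|\kappa|^2)$. The pairs (a) contribute a zero factor unless $\kappa\in3^h\Z^d$. As $9^h\ge\log^2n$, these characters contribute $o(1)$.

By Markov's inequality, the sum is at most $\frac12$ with probability at least $\frac45$. We fix an outcome for which this and \eqref{size} hold. Lemma \ref{table} then applies.

\smallskip\noindent\emph{Step 4: absorption.}
Let $(p_\alpha,u_\alpha)$ list two copies of the tables, together with $d$ extra pairs $(g_i,u)$ in which $u\in\Z^d$ is a rounding of $g_i$. We can arrange that $\sum(p_\alpha-u_\alpha)^2\le CDI$. Also $\sum p_\alpha^2\le B/50$. Hence $\sum u_\alpha^2\le B/4$ if $C_0$ is large.

Let $\mathcal M$ be the group generated by $S(\Z^d)$ and the tensors $x\cdot y$ with $x\in\Z^d$, $y\in\Lambda$. In a basis $(v_i)$ of $\Lambda$, every element of $S(\Lambda)$ has the form $\sum_i(n_iv_i^2+v_i\cdot y_i)$. It is therefore an integral combination of $3d$ squares. Since $|G|^2S(\Lambda)\subset\mathcal M$, Lagrange's theorem gives $w_1,\dots,w_{12d}\in\Lambda$ with
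\[B'=B-\sum u_\alpha^2-\sum w_l^2\in\mathcal M.\]
Only the classes of the $w_l$ in $G$ matter here. By Lemmas \ref{conc} and \ref{round} we may assume $\sum w_l^2\le CdI$, and then $0\le B'\le B$.

Round the columns $a_i$ of $B'^{1/2}$ to $a_i+\zeta_i\in\Z^d$ with $\sum\zeta_i^2\le CdI$. Put $Y_0=-\sum a_i\zeta_i^t$. Then $\|B^{-1/2}Y_0\|\le C\sqrt d$, and
\[B''=B'-\sum(a_i+\zeta_i)^2=Y_0+Y_0^t-\sum\zeta_i^2.\]
Since $B''\in\mathcal M$, we also have $B''\equiv Y_1+Y_1^t$ modulo $S(\Z^d)$ for some matrix $Y_1$ with columns in $\Lambda$.

Apply Lemma \ref{table} to the images of $(Y_0\ee_j,Y_1\ee_j)$ in $H$. Use the extra pairs to supply the missing elements of $\Gamma$. We obtain $z_\alpha\in\Z^d$ and a matrix $N$ with $\|N\|\le C\sqrt d$ such that
\[\sum p_\alpha z_\alpha^t=Y_0-N,\qquad\sum u_\alpha z_\alpha^t-Y_1\ \text{is integral}.\]
The vectors $z_\alpha^t$ of the extra pairs are the rows of $10B^{-1/2}(Y_0-N-\sum_{\rm tables}p_\alpha z_\alpha^t)$, which has norm at most $C\sqrt D$. Hence $\sum z_\alpha^2\le CDI$ over all $\alpha$. Finally, put
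\[F=B-\sum(u_\alpha+z_\alpha)^2-\sum w_l^2-\sum(a_i+\zeta_i)^2=B''-\sum u_\alpha\cdot z_\alpha-\sum z_\alpha^2.\]
This matrix is integral. It equals $N+N^t+\sum(p_\alpha-u_\alpha)\cdot z_\alpha-\sum z_\alpha^2-\sum\zeta_i^2$, so $\|F\|\le CD$.
\end{proof}

\begin{lem}\label{split}
Let $F$ be as in Lemma \ref{reduce}, and let $\{1,\dots,d\}=I_1\sqcup I_2$. Then $F$ is the sum of at most $Cdn^{3/5}$ squares from $\Z^d$ and a block diagonal matrix of norm at most $CD$.
\end{lem}
\begin{proof}
Choose $h$ with $\sqrt D\le3^h<3\sqrt D$. Take the vectors $\gamma=3^{h-l}\ee_i$ for $i\in I_1$ and $1\le l\le h$. Form a batch for each $i$ and each range $2^a\le l<2^{a+1}$. There are at most $CD$ batches and $Cd\sqrt D$ table entries. The sum $\sum\epsilon\gamma$ is uniform in $H=(\Z/3^h\Z)^{I_1}$. By \eqref{mass}, the entries $u_\alpha$ of two copies of the tables satisfy
\[\sum u_\alpha^2\le C\sum_a3^{2^a}9^{h-2^a}I\le CDI.\]
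Apply Lemma \ref{table}, with $\iota=0$, to the columns of the $I_1\times I_2$ block $Y$ of $F$. It gives $z_\alpha\in\Z^{I_2}$ such that $\sum z_\alpha^2\le CDI$ and $3^{-h}(Y-\sum u_\alpha z_\alpha^t)$ is integral. This matrix has norm at most $C\sqrt D$. Adjoin its rows as further $z_\alpha^t$, with the corresponding $u_\alpha=3^h\ee_i$. Then $\sum(u_\alpha+z_\alpha)^2$ has off-diagonal block $Y$ and norm at most $CD$.
\end{proof}

\begin{prop}\label{crit}
There is an absolute constant $C_1$ with the following property. If $A\in S(\Lambda)$ and $A\ge3C_1dL\sum b_i^2$ for some independent $b_1,\dots,b_d\in\Lambda$, then $A$ is a sum of at most $5n^2$ squares.
\end{prop}
\begin{proof}
By Lemma \ref{tiny}, at the cost of $4d^2$ squares we may assume that $\Z^d\subset\Lambda$, $A\ge C_1DI$ and $\det A\le n^{8d}$. Under these hypotheses we use induction on $d$, keeping $n$ fixed. The case $d=1$ is Lagrange's theorem.

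For $d\ge2$, put $\lambda=\lfloor(C_1-C_0)D\rfloor$. Apply Lemmas \ref{reduce} and \ref{split} to $A-\lambda I$, with $|I_1|,|I_2|\le2d/3$. What remains of $A$ is an integral block diagonal matrix $\lambda I+F'$ with $\|F'\|\le CD$. If $C_1$ is large, its eigenvalues lie in $[\frac23C_1D,n^8]$, so both blocks satisfy the hypotheses. The recursion has $O(\log n)$ levels and uses $O(dn^{3/5}\log n)$ squares, which is less than $n^2$.
\end{proof}

Taking $\Lambda=\Z^n$ and $b_i=\ee_i$ proves the first assertion of Theorem \ref{thm3}.

\section{Upper bound for $g_q(n)$}\label{upper}

For a nonempty finite family $P\subset\Z^n$ with mean $\bar v$, let $V_P$ be the span of its differences. Put $\Lambda_P=V_P\cap\Z^n$ and $A_P=\sum_{v\in P}(v-\bar v)^2$. This tensor is positive definite on $V_P$, and $A_{P'}\le A_P$ for $P'\subset P$.

\begin{lem}\label{select}
The family $P_0$ of Proposition \ref{short} has a subfamily $P$ of size $m\ge q^2+2\mu n$ with the following properties. Here $V=V_P$, $d=\dim V$, $\Lambda=\Lambda_P$, $A=A_P$, and the norm is $|\cdot|_A$.

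\emph{(i)} $\Lambda$ has a $(12/\mu)$-flag.

\emph{(ii)} Every $R\in S(\Lambda)$ with $A/100\le R\le A$ is a sum of at most $\mu n/10$ squares.

\emph{(iii)} There are independent $c_1,\dots,c_d\in\Lambda$ with $\sum c_i^2\le CA/(Kq)$ and $\sum|c_i|^2\le C/K$.
\end{lem}
\begin{proof}
Put $\delta(P,U)=\log\det(A_P/U)$ and
\[\Psi(P)=\dim V_P+\min_{U\subset V_P}\bigl(\delta(P,U)/\ell+10\dim U\bigr).\]
The minimum exists because $|P|A_P$ is integral. If $U$ has codimension $j$, the image of $P$ modulo $U$ contains the vertices of a lattice $j$-simplex. So $\delta(P,U)\ge-\log(j+1)\ge-j$, and $0\le\Psi\le11n$.

Choose a nonempty $P\subset P_0$ maximizing $|P|-\mu\Psi(P)$. Then $m\ge|P_0|-11\mu n$. Let $U$ attain the minimum for $P$. We use coordinates in which $A=I$.

\smallskip\noindent\emph{Consequences of extremality.}
Let $\emptyset\ne P'\subset P$, and put $U'=U\cap V_{P'}$ and $W'=U+V_{P'}$. The image of $\Lambda_{P'}$ has finite index in the lattice of $W'/U$, and $A_{P'}/U'\le(A/U)_{W'/U}$. Hence $\delta(P',U')\le\delta(P,U)-\delta(P,W')$. The choice of $P$ now gives
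\begin{equation}\label{robust}
m-|P'|\ge\mu\bigl(d-\dim V_{P'}+\delta(P,W')/\ell\bigr)\ge\tfrac12\mu(d-\dim V_{P'}).
\end{equation}
In particular, deleting one point $v$ does not change $V$. It subtracts $\frac m{m-1}(v-\bar v)^2$ from $A$, and so it lowers $\delta(P,U)$ by at least $\dist(v-\bar v,U)^2$. Therefore
\begin{equation}\label{lev}
\dist(v-\bar v,U)^2\le\ell/\mu\qquad(v\in P).
\end{equation}

For $U''\subset U$, minimality gives $\log\det(A_U/U'')\ge10\ell\dim(U/U'')$. Repeated use of Minkowski's theorem yields an $ne^{-10\ell}$-flag of $\Lambda\cap U$. By Lemma \ref{round}(1), every point of $U$ is within $e^{-4\ell}$ of $\Lambda\cap U$, and $U$ has a basis of lattice vectors of norm at most $e^{-4\ell}$. We call it the short basis.

Give each of the $m^2$ differences $z=v-v'$ the weight $1/(2m)$. The weighted sum of the $z^2$ is $I$. For a subspace $W$ of codimension $j$, let $\omega(W)$ be the total weight outside $W$. Applying \eqref{robust} to the families $P\cap(v'+W)$ gives $\omega(W)\ge\mu j/4$. So for $j\ge1$, a random difference $z\notin W$ satisfies
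\begin{equation}\label{avg}
\E z^2\le\frac I{\omega(W)}\le\frac{4I}{\mu j},\qquad\E\dist(z,W)^2\le\frac4\mu.
\end{equation}

\smallskip\noindent\emph{Proof of} (i) \emph{and} (ii).
We use the upper barrier lemma \cite[Lemma 3.3]{BSS}. For symmetric $M<uI$, put $\Phi_u(M)=\tr(uI-M)^{-1}$ and
\[Q=\frac{((u+1)I-M)^{-2}}{\Phi_u(M)-\Phi_{u+1}(M)}+((u+1)I-M)^{-1}.\]
The lemma says that if $t>0$ and $z^tQz\le1/t$, then $M+tz^2<(u+1)I$ and $\Phi_{u+1}(M+tz^2)\le\Phi_u(M)$. The denominator above is at least the trace of the numerator, so $\tr Q\le1+\Phi_u(M)$.

Let $m_1=8000C_1n^2L$ and $t=m_1/6$. Start with the short basis, $W=U$, $M=0$ and $u=d$. While $\omega(W)\ge m_1$, \eqref{avg} and Markov's inequality give a difference $z\notin W$ with $z^tQz\le1/t$ and $\dist(z,W)^2\le12/\mu$. Adjoin $z$ to $W$, add $tz^2$ to $M$, and add $1$ to $u$. We end with $\omega(W)<m_1$ and a basis $b_1,\dots,b_k\in\Lambda$ of $W$ such that
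\[\sum_{i\le k}b_i^2\le(2d/t+ne^{-8\ell})I\le(13n/m_1)I.\]
By \eqref{avg} this basis extends to a $(12/\mu)$-flag, which proves (i).

Since $\omega(W)<m_1$, some family $P'=P\cap(v'+W)$ omits fewer than $2m_1$ points. By \eqref{robust}, $\delta(P,W')\le2m_1\ell/\mu$, where $W'=U+V_{P'}\subset W$. The lattice of $W/W'$ has covolume at most $1$, because $W$ is spanned by lattice vectors of norm at most $1$. Thus $\delta(P,W)\le\delta(P,W')$.

For $R$ as in (ii), it follows from \eqref{mu} that
\[d+\log\det(R/W)\le n+2m_1\ell/\mu\le C\mu/K.\]
Our flag is a $(1200/\mu)$-flag for $|\cdot|_R$, so Lemma \ref{pivot} applies if $K$ is large. After subtracting at most $C\mu$ squares, we are left with an element of $S(\Lambda\cap W)$ that is at least
\[\tfrac12R_W\ge\tfrac1{200}A_W\ge3C_1nL\sum_{i\le k}b_i^2.\]
Proposition \ref{crit} gives (ii), since $C\mu+5n^2\le\mu n/10$.

\smallskip\noindent\emph{Proof of} (iii).
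Starting again from $U$, successively adjoin random differences $z$ outside the current span. Let $z^\perp$ be the component orthogonal to $U$, and let $M=\sum(z^\perp)^2$. Put $w=\mu/(4\ell)$, so that $w|z^\perp|^2\le1$ by \eqref{lev}. We use the Golden--Thompson inequality $\tr e^{X+Y}\le\tr(e^Xe^Y)$ and the bound $e^Y\le I+2Y$ for $0\le Y\le I$. With \eqref{avg} and \eqref{mu} we get
\[\E\tr e^{wM}\le n\prod_{j\le n}\Bigl(1+\frac2{\ell j}\Bigr)\le Cn,\qquad
\E\tr M\le\frac4\mu\sum_{j\le n}\min\Bigl\{\frac nj,\ell\Bigr\}\le\frac CK.\]
So some outcome has $\|M\|\le C\ell^2/\mu\le C/(Kq)$ and $\tr M\le C/K$. Reduce each $z$ modulo $\Lambda\cap U$ to within $e^{-4\ell}$ of $z^\perp$, and adjoin the short basis. This gives the vectors $c_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
It suffices to shorten $\sum_{v\in P}(1,v)^2$ for the family $P$ of Lemma \ref{select}. After a substitution $(t,u)\mapsto(t,u-tv_0)$ we may assume that $0\in P\subset\Lambda$. Call $(t,u)\in\Z\oplus\Lambda$ a \emph{row}, and put $y=u-t\bar v$. A family of rows gives the required identity exactly when
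\begin{equation}\label{moments}
\sum t^2=m,\qquad\sum ty=0,\qquad\sum y^2=A.
\end{equation}
We satisfy these three conditions in turn.

\smallskip\noindent\emph{The first condition.}
Let $t_i=2^{k-i}q-1$ for $1\le i\le k$, with $k$ maximal subject to $T=\sum t_i^2\le m-\mu n$. Then $1\le k\le C\ell$, and consecutive terms have ratio between $2$ and $3$. Maximality gives $T+9t_1^2>m/2$. Hence $T\ge m/20$ and $t_1^2\ge m/30$. We shall use one row for each $t_i$, and $m'=m-T$ rows with $t=1$. Note that $\mu n\le m'\le0.95m$ and $k+m'<m$.

Let $N=(n+1)^2$ and $\theta=(m'+N)/m\le0.96$. By Carath\'eodory's theorem, $\theta\sum_P(1,v)^2=\sum\omega_v(1,v)^2$ with $\omega_v\ge0$ and at most $N$ nonzero terms. Choose integers $0\le\omega_v'\le\omega_v$ with sum $m'$, and take the row $(1,v)$ with multiplicity $\omega_v'$. These rows contain at least $(m'-2N)/3\ge\mu n/4$ disjoint triples of equal rows. They satisfy $\sum y^2\le0.96A$. By the Cauchy--Schwarz inequality, their sum $f=\sum y=-\sum(\omega_v-\omega_v')(v-\bar v)$ has $|f|^2\le N$.

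\smallskip\noindent\emph{The second condition.}
Choose the rows $(t_i,u_i)$ successively, with $u_i\in2\Lambda$, in the form
\[y_1=\zeta_1-f/t_1,\qquad y_i=\zeta_i-(t_{i-1}/t_i)\zeta_{i-1}\quad(i>1).\]
For $i<k$ use Lemma \ref{round}(1), with the flag of Lemma \ref{select}(i) doubled. For $i=k$ use Lemma \ref{round}(2), with the vectors $2c_j$. By Lemma \ref{conc} we can arrange that
\[\sum_{i\le k}y_i^2\le C\Bigl(\frac Nm+\frac{k+n}\mu+\frac1K\Bigr)A\le\frac CKA.\]
Over all rows we now have $\sum ty=(q-1)\zeta_k$. This vector also equals $\sum tu-m\bar v$, so it lies in $\Lambda$. By Lemma \ref{round}(2),
\[-(q-1)\zeta_k=c_0+\sum_{j=1}^d\alpha_jc_j,\qquad\alpha_j\in\Z,\quad|\alpha_j|\le2q,\quad c_0\in\Lambda,\quad|c_0|^2\le C/K.\]
Add $c_0$ and, for each $j$, $|\alpha_j|$ copies of $\operatorname{sgn}(\alpha_j)c_j$ to the second coordinates of distinct rows with $t=1$. Now $\sum ty=0$. At most $2qn+1$ rows have changed, so at least $\mu n/5$ triples survive. The squares of the added vectors sum to at most $CA/K$. Hence $\sum y^2\le0.97A$ if $K$ is large.

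\smallskip\noindent\emph{The third condition.}
Put $R=A-\sum y^2$. By the first two conditions, $R=\sum_P(1,v)^2-\sum(t,u)^2$, so $R\in S(\Lambda)$. Every row has $u\equiv tu\pmod{2\Lambda}$, and $\sum tu=\sum_Pv$. Thus, for every homomorphism $\phi:\Lambda\to\Z$,
\[\phi^tR\phi\equiv\sum_P\phi(v)-\sum\phi(u)\equiv0\pmod2.\]
It follows that $R\equiv\sum_{i\le d}x_i\cdot x_i'$ modulo $2S(\Lambda)$ for some $x_i,x_i'\in\Lambda$. Only their classes modulo $2\Lambda$ matter. By Lemmas \ref{conc} and \ref{round} we may assume $\sum(x_i^2+x_i'^2)\le CnA/\mu$. Then
\[R=\sum_{i\le d}\bigl(x_i^2+x_i'^2+(x_i+x_i')^2\bigr)+2R',\qquad R'\in S(\Lambda),\quad A/100\le R'\le A.\]
By Lemma \ref{select}(ii), $R$ is a sum of at most $d+\mu n/10\le\mu n/5$ tensors $x^2+x'^2+(x+x')^2$. Those coming from $R'$ have $x'=0$.

For each of these tensors, replace a triple of equal rows $(1,u)$ by
\[(1,u+x),\qquad(1,u+x'),\qquad(1,u-x-x').\]
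This preserves the first two sums in \eqref{moments} and adds the tensor to the third. So \eqref{moments} holds with $k+m'<m$ rows, all having $t\equiv\pm1\pmod q$.
\end{proof}

\section{Lower bounds}\label{lower}

We use the following count twice. The number of $u\in\Z^M$ with $|u|^2=\tau\ge1$ is at most
\begin{equation}\label{count}
\binom{2M+\tau}\tau\le\bigl(e(1+2M/\tau)\bigr)^\tau,
\end{equation}
because $\sum|u_i|\le\tau$.

\begin{prop}\label{low}
There is a sum of squares $A\in S(\Z^n)$ such that $A+I$ is not a sum of fewer than $cn^2/\log^2n$ squares.
\end{prop}
\begin{proof}
Put $s=\lceil\log n\rceil$, $m=\lfloor e^{-3}n^2/s^2\rfloor$, $x=e^{-12}n/s$ and $p=x^{-2/(s-1)}$. Then $m(s/n)^2\le p\le1$. Choose independent uniform $s$-subsets $S_1,\dots,S_m$ of $\{1,\dots,n\}$, and let $A=\sum\mathbf 1_{S_i}^2$. Call an $s$-set $S$ a \emph{clique} if $A_{ij}>0$ for all distinct $i,j\in S$.

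Suppose that $S$ is a clique, and let $\mathcal F$ be the set of intersections $S\cap S_i$ with at least three elements. Each pair in $S$ that lies in no member of $\mathcal F$ is itself an intersection. Distinct intersections come from distinct indices $i$. Summing over $\mathcal F$, we see that a fixed $S$ is a clique with probability at most
\[p^{\binom s2}\prod_{F\subset S,\ |F|\ge3}\Bigl(1+m(s/n)^{|F|}p^{-\binom{|F|}2}\Bigr)
\le x^{-s}\exp\Bigl(\sum_{k=3}^s\binom skme^{-12k}x^{-\frac{k(s-k)}{s-1}}\Bigr).\]
A term with $k\le s/4$ is at most $n^2(sx^{-3/4})^k$, and the terms with $k>s/4$ total at most $2^sn^2e^{-3s}$. So the sum is $o(1)$, and the expected number of cliques is at most $2e^{13s}$.

Hence at least half of the sequences $(S_i)$ give at most $e^{14s}$ cliques. Each $S_i$ is a clique, so at most $e^{14sm}$ of these sequences give the same $A$. We obtain at least $(e^{-15}n/s)^{sm}$ matrices $A$.

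Suppose that each $A+I$ is a sum of at most $r\le m$ squares. It has trace $sm+n$, so \eqref{count} gives
\[(e^{-15}n/s)^{sm}\le\Bigl(e\Bigl(1+\frac{2rn}{sm}\Bigr)\Bigr)^{sm+n}\le\Bigl(e^2\Bigl(1+\frac{2rn}{sm}\Bigr)\Bigr)^{sm}.\]
Therefore $r\ge cm$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
The upper bounds follow from Proposition \ref{short}, as explained in Section \ref{geom}. Proposition \ref{low} gives the lower bound for $g_\Z(n)$.

Write $A+I=\sum v_i^2$ with $v_1=0$, and put
\[f(x_0,\mathbf x)=\sum_i\bigl(qx_0+q\langle v_i,\mathbf x\rangle+1\bigr)^2.\]
Its quadratic part is positive definite, and every term vanishes at $(-1/q,\mathbf 0)$. So $f$ is complete. An expression \eqref{rep} for $f$ writes $A+I$ as a sum of $r$ squares. Thus $g_q(n+1)\ge cn^2/\log^2n$. Bounded $n$ are covered by decreasing $c$.

Next let $M=q^2-2q$. If $M<n$, then $g_q(n)\ge n>M$ by rank. Otherwise take
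\[f=(M-n)(qx_1+1)^2+\sum_{i=1}^n(qx_i+1)^2.\]
Then $f(\mathbf 0)=M<(q-1)^2$. In any expression \eqref{rep} with $a=1$, every square must take the value $1$ at $\mathbf 0$. Hence $r=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Only the second assertion remains. We use Maurey's empirical method (see \cite{Pi}) at many scales. Let $\lambda=\lceil\varepsilon nL\rceil$ for a small absolute $\varepsilon>0$. Let $F$ be a random symmetric matrix with zero diagonal, whose entries above the diagonal are independent and uniform in $\Z\cap[-\sqrt n,\sqrt n]$. Lemma \ref{conc}, applied to the columns of its upper triangular part, gives $\|F\|\le Cn\le\lambda$ with probability at least $\frac12$. It therefore suffices to show that $X=2\lambda I+F$ is a sum of squares with probability $o(1)$.

Let $J$ run over the powers of $2$ in $[\sqrt{\log n},\frac12\log n]$. There are at least $L/2$ of them. For nonzero $u\in\Z^n$ put
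\[\kappa(u)=|u|^2\log(e+en/|u|^2),\qquad p_J(u)=\min\{1,e^J|u|^2/n\}.\]
Splitting the sum at $J=\frac12\log(n/|u|^2)$ gives $\sum_Jp_J(u)\kappa(u)/J\le C|u|^2$.

Suppose that $X=\sum u_i^2$ with all $u_i\ne0$. Since $\sum|u_i|^2=2\lambda n$, some $J$ satisfies $\sum_ip_J(u_i)\kappa(u_i)\le C\varepsilon Jn^2$. Keep each $u_i$ independently with probability $p_J(u_i)$, and let $X'=\sum_{\rm kept}u_i^2/p_J(u_i)$. The expected squared Frobenius distance from $X'$ to $X$ is at most $2\lambda n^2e^{-J}$. By Markov's inequality, some outcome has
\[\sum_{\rm kept}\kappa(u_i)\le C\varepsilon Jn^2,\qquad\tr\bigl((X-X')(X-X')^t\bigr)\le6\lambda n^2e^{-J}.\]

By \eqref{count}, $\sum_{u\ne0}e^{-4\kappa(u)}\le\sum_{\tau\ge1}e^{-2\tau}<\frac12$. So at most $2e^{4M}$ finite sequences have total $\kappa$ at most $M$. For each $J$, this leaves at most $2e^{C\varepsilon Jn^2}$ possibilities for $X'$. Counting integer points in a ball of dimension $\binom n2$, we see that $X$ lies so close to a given $X'$ with probability at most
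\[(CLe^{-J})^{\frac12\binom n2}\le e^{-Jn^2/5}.\]
If $\varepsilon$ is small, the sum over $X'$ and $J$ is $o(1)$.
\end{proof}

\end{document}
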